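\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LC}{\mathcal C}
\newcommand{\LF}{\mathcal F}
\newcommand{\LT}{\mathcal T}
\newcommand{\LQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm d}

\title{Peano Curve of the Massive Uniform Spanning Tree\\ in Dobrushin Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
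\maketitle

\begin{abstract}
We prove that the Peano curve of the massive uniform spanning tree has a scaling limit, and that the limit is a Loewner curve driven by $\sqrt8$ times a Brownian motion plus an explicit drift. This establishes the case $\kappa=8$ of the massive SLE programme of Makarov and Smirnov. In contrast with massive $\SLE_2$ and $\SLE_4$, the limit is singular with respect to the critical curve. Its range has positive expected area but is nowhere dense, and its drift is locally integrable but not locally square integrable.
\end{abstract}

\section{Introduction}

This paper identifies the scaling limit of the Peano curve of the massive uniform spanning tree. Let $\Omega$ be a bounded domain whose boundary is a simple $C^1$ curve, and let $a,b$ be distinct boundary points. The counterclockwise arc $(ba)$ is called wired and the arc $(ab)$ is called free. Curves are compared in the uniform distance modulo reparametrization.

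We discretize as in \cite[Section~4.1]{LSW}. The domain $\Omega^\delta$ is bounded by a simple path $\alpha^\delta$ of $\delta\Z^2$, a simple path $\beta^\delta$ of the dual lattice, and two short segments through points $a^\delta,b^\delta$. We assume that $\alpha^\delta\to(ba)$ and $\beta^\delta\to(ab)$ as curves. Take the part of $\delta\Z^2$ in $\Omega^\delta$ and contract $\alpha^\delta$ to one vertex $\partial$.

Fix $m>0$. The \emph{massive spanning tree} $\LF^\delta$ is a random spanning forest of this graph, with one root in each component that does not contain $\partial$. Its probability is proportional to
\[(m^2\delta^2)^{\#\text{roots}}.\]
Let $\LC^\delta$ be the component of $\partial$. The \emph{massive Peano curve} $\gamma^\delta$ is the contour of $\LC^\delta$: the simple path from $a^\delta$ to $b^\delta$ that keeps $\LC^\delta$ on its left at distance $\delta/4$. For $m=0$ we get the uniform spanning tree (UST) $\LT^\delta$ and its Peano curve $\eta^\delta$, which converges to $\SLE_8$.

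The limit of $\gamma^\delta$ is described by Green functions with mixed boundary conditions. A \emph{mixed domain} is a bounded domain $D$ together with a conformal map $Z:D\to\HH$. The arc sent to $(-\infty,0)$ is absorbing, and the arc sent to $(0,\infty)$ is reflecting. With $\zeta=\sqrt{Z(z)}$ and $\omega=\sqrt{Z(w)}$, put
\begin{equation}\label{eq:G}
G_D(z,w)=\frac1{2\pi}\log\left|\frac{(\zeta+\omega)(\zeta+\bar\omega)}{(\zeta-\omega)(\zeta-\bar\omega)}\right|,
\qquad P_D(z)=\Re\frac1\zeta .
\end{equation}
These are the Green function of $-\nabla^2$ and the Poisson kernel at the junction $Z^{-1}(0)$. Kernels act on functions by integration against Lebesgue measure, and are set to zero outside $D$.

\begin{lemma}\label{lem:res}
The Green function $G^m_D$ of $-\nabla^2+m^2$ with the same boundary conditions is symmetric, and satisfies $0\le G^m_D\le G_D$, $m^2G^m_D1\le1$ and
\begin{equation}\label{eq:res}
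G_D=G_D^m+m^2G_D^mG_D .
\end{equation}
If $u\in L^2(D)$ and $u+m^2G_Du=f$, then $u=f-m^2G^m_Df$.
\end{lemma}
\begin{proof}
Pull back to $D$ a Brownian motion in $\HH$ that is reflected on $(0,\infty)$ and absorbed on $(-\infty,0)$. Change time so that its generator is $\nabla^2$, and kill it at rate $m^2$. We take its Green function as the definition of $G_D^m$, and \eqref{eq:res} is the resolvent identity. The function $G_D(z,\cdot)$ is bounded away from $z$, so it lies in $L^2$. Thus $m^2G^m_DG_D|u|\le G_D|u|<\infty$, and we may apply $1-m^2G_D^m$ to the equation.
\end{proof}

The massive Poisson kernel is $P^m_D:=P_D-m^2G^m_DP_D$. Fix a conformal map $\varphi:\Omega\to\HH$ with $\varphi(a)=0$ and $\varphi(b)=\infty$. It makes $\Omega$ a mixed domain. Suppose that $\varphi(\gamma)$ generates a Loewner chain $\partial_tg_t=2/(g_t-W_t)$. The component $H_t$ of $\Omega\setminus\gamma[0,t]$ adjacent to $b$ is then a mixed domain with $Z_t=g_t\circ\varphi-W_t$. We write $G_t,G^m_t,P_t,P^m_t$ for its kernels.

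\begin{theorem}\label{thm:main}
As $\delta\to0$, the curve $\gamma^\delta$ converges in law to a continuous curve $\gamma$ from $a$ to $b$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item\label{it:1} Let $\eta$ be $\SLE_8$ in $(\Omega;a,b)$, and let $z_1,\dots,z_k\in\Omega$ be distinct. Let $S$ be the union of the left boundaries of $\eta$ at the times when it hits these points, and make both sides of $S$ absorbing. Then
\begin{equation}\label{eq:law}
\PP[\gamma\text{ visits }z_1,\dots,z_k\text{ in this order}]
=\E\big[e^{-\Lambda(S)};\ \eta\text{ visits }z_1,\dots,z_k\text{ in this order}\big],
\end{equation}
where $\Lambda(S)=\int_0^m2\mu\int_\Omega(G^\mu_\Omega-G^\mu_{\Omega\setminus S})(x,x)\,\ud x\,\ud\mu$. The curve $\gamma$ is determined by the order in which it visits rational points, so \eqref{eq:law} determines its law.
\item\label{it:2} The curve $\varphi(\gamma)$ generates a Loewner chain on $[0,\infty)$. Its driving function satisfies
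\begin{equation}\label{eq:sde}
\ud W_t=\sqrt8\,\ud B_t-\lambda_t\,\ud t,\qquad
\lambda_t=\frac{8m^2}{\pi}\int_{H_t}P_t(w)P^m_t(w)\,\ud w,
\end{equation}
where $B$ is a standard Brownian motion and $\lambda$ is nonnegative and locally integrable.
\item\label{it:3} We have $\PP[z\in\gamma]=1-m^2(G^m_\Omega1)(z)>0$ for $z\in\Omega$, and the range of $\gamma$ is almost surely nowhere dense. For every $t>0$, the law of $\gamma[0,t]$ is singular with respect to that of $\eta[0,t]$, and $\int_0^t\lambda_s^2\,\ud s=\infty$ almost surely.
\end{enumerate}
\end{theorem}

The proof has two parts.
\begin{itemize}
\item Section~\ref{sec:curve} proves convergence. A monotone coupling exhibits $\gamma^\delta$ as $\eta^\delta$ with some loops skipped, which gives tightness. The limit is then identified by comparing finite subtrees of $\LC^\delta$ with those of the UST.
\item Section~\ref{sec:chain} derives \eqref{eq:sde} by the method of Liu and Wu \cite[Section~3]{LW}. They take as observable the conditional density of the endpoint of a branch, and express it by a kernel with mixed boundary conditions. They then obtain the semimartingale property of $W$ from the implicit function theorem, and separate drift from quadratic variation by moving the endpoint. Here the endpoint is a root, and its density is $m^2G^m_t$. This kernel depends on the whole domain $H_t$, so we first run the argument on the explicit kernel $G_t$. The new point is that $G_t$ is only a \emph{sub}martingale, yet this inequality already forces $\langle W\rangle_t=8t$.
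\end{itemize}

We close the introduction by describing earlier work.
\begin{itemize}
\item Lawler, Schramm and Werner \cite{LSW} treat $m=0$, building on Schramm \cite{Sch}. Critical Peano curves and branches with several wired arcs are studied in \cite{HLW,LPW,LW}.
\item Makarov and Smirnov \cite{MS} proposed that massive perturbations of several critical models, the UST among them, converge to SLE with a drift that turns a massive observable into a martingale. The drift in \eqref{eq:sde} is the one this principle suggests. To our knowledge, neither convergence nor the Loewner description has been proved before for the spanning tree.
\item Chelkak and Wan \cite{CW} proved convergence for massive loop-erased random walk; see \cite{BHS,BS} for developments. Papon \cite{Pap} treated the massive harmonic explorer and massive $\SLE_4$, and Park \cite{Park} the observables of the massive FK--Ising model. Massive $\SLE_2$ and $\SLE_4$ are absolutely continuous with respect to their critical versions, and this is how \cite{CW} obtains the semimartingale property. Theorem~\ref{thm:main}\,\ref{it:3} shows that this route is closed for $\kappa=8$.
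\item Near-critical percolation interfaces are also singular with respect to critical ones \cite{NW}. The near-critical forests of \cite{BDW} are obtained by cutting the UST independently, and form a different model.
\end{itemize}

\section{Massive Peano curve: the limiting curve}\label{sec:curve}

The setting is that of Theorem~\ref{thm:main}. Put $\LQ=\Omega\cap\mathbb Q^2$, and let $z^\delta$ denote a vertex nearest to $z$. This section proves the following.

\begin{proposition}\label{prop:curve}
The curve $\gamma^\delta$ converges in law. Its limit satisfies Theorem~\ref{thm:main}\,\ref{it:1} and the first sentence of Theorem~\ref{thm:main}\,\ref{it:3}.
\end{proposition}

We collect estimates on Green functions in Section~\ref{sub:green}, compare $\gamma^\delta$ with $\eta^\delta$ in Section~\ref{sub:compare}, and conclude in Section~\ref{sub:proofcurve}.

\subsection{Green functions with mixed boundary conditions}\label{sub:green}

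We use two kinds of discrete mixed domains $D^\delta$. The first is $\Omega^\delta$ minus a union of branches attached to $\alpha^\delta$, and these branches are absorbing. The second is $\Omega^\delta\setminus\gamma^\delta[0,n]$. In it, the vertices already found to be in $\LC^\delta$ are absorbing, and the edges crossed by the curve are deleted. So the left side of the curve absorbs and its right side reflects.

Let $\Delta f(x)=\sum_{y\sim x}(f(x)-f(y))$, with zero values at absorbing vertices. Put $G^m_\delta=(\Delta+m^2\delta^2)^{-1}$. Put $G_\delta=\Delta^{-1}$ on the components that have an edge to $\partial$. Both are extended to $\C$ as piecewise constant functions, so that \eqref{eq:res} holds for them too. We write $D^\delta\to D$ if $(Z^\delta)^{-1}\to Z^{-1}$ locally uniformly in $\HH$.

\begin{lemma}\label{lem:green}
Suppose $D^\delta\to D$ and $z\in D$.
\begin{enumerate}[label=(\alph*)]
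\item We have $G_\delta(z,\cdot)\to G_D(z,\cdot)$ locally uniformly in $D\setminus\{z\}$, and
\begin{equation}\label{eq:logbound}
G_\delta(z,x)\le C+C\log_+\frac1{|z-x|\vee\delta}\qquad\text{for all }x .
\end{equation}
The constant is uniform when $Z^\delta(z)$ stays in a compact subset of $\HH$ and $\dist(z,\partial D^\delta)$ is bounded below.
\item If an open disc $U$ is disjoint from $D$ and contained in all the $D^\delta$, then $\int_UG^m_\delta(z,x)\,\ud x\to0$.
\item If $\int_{\C\setminus D}G^m_\delta(z,x)\,\ud x\to0$, then $G^m_\delta(z,\cdot)\to G^m_D(z,\cdot)$ in $L^2(\C)$ and locally uniformly in $D\setminus\{z\}$. Moreover $(G_\delta-G^m_\delta)(z,z)\to(G_D-G_D^m)(z,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We adapt the conjugate function argument of \cite[Section~4.2]{LSW}. Choose $r$ with $B(z,4r)\subset D^\delta$. A walk started on $\partial B(z,2r)$ is absorbed before it meets $B(z,r)$ or the reflecting arc with probability bounded below, by convergence of harmonic measure \cite{CS}. So the number of its returns to $B(z,r)$ has a geometric tail. This gives \eqref{eq:logbound}.

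Let $u=G_\delta(z,\cdot)$, and let $M$ be its maximum outside $B(z,r)$. Testing the equation for $u$ against $u\wedge M$ shows that the Dirichlet energy of $u$ outside $B(z,r)$ is at most $M$. The discrete conjugate $v$ of $u$ has the same energy there, and is constant along the reflecting arc.

Fix $p\in\mathbb R\setminus\{0\}$ and a small $\rho>0$. By Wolff's length--area lemma, a crosscut of $D^\delta$ of diameter at most $\rho$ cuts off the preimage of a neighbourhood of $p$, and this neighbourhood does not depend on $\delta$. Consider the circles centred on the crosscut with radii in $(\rho,\sqrt\rho)$. Each contains a crosscut that cuts off the same set. By the Beurling estimate, it has both ends on the arc containing $p$. By Cauchy--Schwarz, the oscillation of $u$ (if $p<0$) or of $v$ (if $p>0$) is $O(|\log\rho|^{-1/2})$ along the lattice approximation of one of these crosscuts. The maximum principle extends this bound to the set cut off.

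Hence any subsequential limit of $u$ is harmonic, has the logarithmic pole of $G_D$, and is bounded away from $z$. It vanishes on the open absorbing arc, and its conjugate is constant on the open reflecting arc. By reflection it equals $G_D(z,\cdot)$.

(b) By \eqref{eq:logbound}, it suffices to treat a smaller concentric disc $U'$. The set $Z^\delta(U')$ shrinks to a boundary point along subsequences. So Wolff's lemma gives crosscuts of diameter $\rho_\delta\to0$ that separate $U'$ from $B(z,r)$. Let $f$ vanish on the side containing $z$. On the other side, let $f$ rise from $0$ to $1$ as a logarithm of the distance to the crosscut, with $f=1$ on $U'$. The energy of $f$ on the edges between non-absorbing vertices is $O(1/|\log\rho_\delta|)$.

Test the equation for $u=G_\delta^m(z,\cdot)$ against $f$. The edges to $\partial$ contribute nonnegative terms, so
\[m^2\int fu\le\Big|\sum\nabla f\,\nabla u\Big|.\]
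The energy of $u$ outside $B(z,r)$ is bounded as in (a). So the right side tends to zero.

(c) By \eqref{eq:logbound}, the functions $G^m_\delta(z,\cdot)$ have weak subsequential limits $u$ in $L^2$, and $u=0$ off $D$ by assumption. By (a), the discrete resolvent identity passes to the limit at each $y\in D$ and gives $u+m^2G_Du=G_D(z,\cdot)$. Lemma~\ref{lem:res} yields $u=G^m_D(z,\cdot)$. The same identity then gives locally uniform convergence of $(G_\delta-G^m_\delta)(z,\cdot)$ in $D$. Convergence in $L^2$ follows from \eqref{eq:logbound}.
\end{proof}

\subsection{Comparison with the uniform spanning tree}\label{sub:compare}

We use the following facts about the critical model. Part (a) is \cite[Theorems~4.7 and~4.8]{LSW}, with standard properties of $\SLE_8$. Parts (b) and (c) come from the description of the limiting tree and dual tree in \cite[Theorem~11.1]{Sch}, which is applied to the present boundary conditions in \cite[Section~4.3]{LSW}.

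\begin{theorem}\label{thm:input}
\begin{enumerate}[label=(\alph*)]
\item The curve $\eta^\delta$ converges in law to $\SLE_8$. The limit $\eta$ is space-filling, its hull at each time equals its range, and it reaches $b$ only at its end. A fixed $z\in\Omega$ is almost surely visited exactly once, at a time $\tau_z$.
\item Jointly with $\eta^\delta$, the branch of $\LT^\delta$ from $z^\delta$ converges to a simple curve $S_z$, the left boundary of $\eta$ at time $\tau_z$. It lies in $\Omega$ except for its endpoint on $(ba)$. The complement in $\Omega$ of finitely many such curves is simply connected.
\item For every $\eps>0$ there is $r>0$ such that, for small $\delta$, the following holds with probability at least $1-\eps$. No piece of a branch of $\LT^\delta$ with diameter at least $\eps$ stays within distance $r$ of $\partial\Omega$.
\end{enumerate}
\end{theorem}

Join each vertex to $\partial$ by an extra edge of conductance $m^2\delta^2$. Then $\LF^\delta$ is the weighted spanning tree of the enlarged graph, and the roots are the vertices whose extra edge is used. So Wilson's algorithm \cite{Wil} samples $\LF^\delta$ by killed random walks. In particular,
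\begin{equation}\label{eq:root}
\PP[z^\delta\text{ has root }x]=m^2\delta^2G^m_\delta(z^\delta,x).
\end{equation}
Conditioning $\LF^\delta$ to have no root gives the UST. Negative association (\cite{FM}, \cite[Section~4.2]{LP}) and Strassen's theorem therefore give a coupling with
\begin{equation}\label{eq:dom}
\LF^\delta\subset\LT^\delta .
\end{equation}
The same holds with any larger set wired to $\partial$.

Under \eqref{eq:dom}, the tree $\LC^\delta$ is obtained by pruning subtrees from $\LT^\delta$. The curve $\eta^\delta$ goes around each maximal pruned subtree during a time interval, which we call \emph{skipped}. Its positions at the two ends of such an interval are within distance $\delta$. The curve $\gamma^\delta$ agrees with $\eta^\delta$ outside the skipped intervals, and crosses a single edge during each of them.

In this common parametrization, the modulus of continuity of $\gamma^\delta$ is at most that of $\eta^\delta$ plus $O(\delta)$. Hence the pair is tight. We pass to a subsequence and a coupling in which $(\eta^\delta,\gamma^\delta)\to(\eta,\gamma)$ uniformly on $[0,1]$, almost surely.

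\begin{lemma}\label{lem:visit}
Almost surely $\gamma[0,u]\subset\eta[0,u]$ for all $u$. For fixed $z\in\Omega$, almost surely $\gamma$ visits $z$ at most at the time $\tau_z$. The indicator of $\{z^\delta\in\LC^\delta\}$ converges in probability to that of $\{z\in\gamma\}$.
\end{lemma}
\begin{proof}
Fix $u$. Let $J^\delta$ be the skipped interval containing $u$, or $\{u\}$ if there is none. Along a subsequence $J^\delta\to J$. Then $\gamma$ is constant on $J$, and its value is that of $\eta$ at both ends of $J$. This proves the inclusion. It also shows that either $\gamma(u)=\eta(u)$ or $\gamma(u)$ is a double point of $\eta$, which gives the second claim.

If $z\notin\gamma$, then $z^\delta\notin\LC^\delta$ for small $\delta$. Suppose $z\in\gamma$, so that $\gamma(\tau_z)=z$. If $z^\delta$ were in a pruned subtree of diameter at least $\eps$ for infinitely many $\delta$, then $\tau_z$ would lie in a nontrivial limit interval $J$. This would make $z$ a double point. On the other hand, if $z^\delta$ is in a pruned subtree of diameter less than $\eps$, then its root is within distance $\eps$. By \eqref{eq:root} and \eqref{eq:logbound}, this has probability $O(\eps^2\log\frac1\eps)$.
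\end{proof}

\begin{lemma}\label{lem:dense}
Almost surely, $\gamma$ visits a point of $\LQ$ inside every time interval on which it is not constant.
\end{lemma}
\begin{proof}
All estimates below are uniform in small $\delta$.

\emph{Step 1: branches are met from both sides.} Fix $z\in\LQ$ and $\eps>0$. We claim that there is a finite $A\subset\LQ$ for which the following holds with probability at least $1-\eps$. If $z^\delta\in\LC^\delta$, then each side of each piece of its branch of diameter at least $\eps$ is joined by the branch of a point of $A$.

Indeed, on this event the branch is that of $\LT^\delta$, so it converges to the simple curve $S_z$. It is therefore enough to treat finitely many subarcs of $S_z$. For a given subarc and side, take $y\in\LQ$ very close to an interior point of the subarc, on that side. Run Wilson's algorithm from $z^\delta$ and then from $y^\delta$. By the Beurling estimate, with probability as close to one as we wish, the second walk hits the subarc from that side before it is killed or moves far. The same argument applies to the inner side of $\alpha^\delta$.

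\emph{Step 2: finitely many branches contain the long paths.} Fix a compact $\Omega'\subset\Omega$, a slightly larger one $\Omega''$, and $\eps>0$. Run Wilson's algorithm for $\LF^\delta$ from the points of $\rho\Z^2\cap\Omega''$, where $\rho$ is rational. Call the union of their branches the skeleton.

Call a starting point bad if its own walk is killed within distance $\rho/3$ of it. Given the earlier walks, this has probability $O(\rho^2\log\frac1\rho)$. So with probability tending to one as $\rho\to0$, no two neighbouring starting points are bad. A starting point that is not bad lies in a component of the skeleton of diameter at least $\rho/3$.

Given the skeleton, the rest of $\LF^\delta$ is dominated by the UST in which the skeleton is wired. Sample this UST by Schramm's multiscale scheme, using in generation $j$ a net of mesh $2^{-j}\rho$ near $\Omega'$. A walk of generation $j$ travels distance $L2^{-j}\rho$ before stopping with probability at most $Ce^{-cL}$. Take $L=j^2+\rho^{-1/2}$ and use a union bound. With probability tending to one, every branch started in $\Omega'$ then meets the skeleton within distance $\eps$. So every path of $\LF^\delta$ in $\Omega'$ that avoids the skeleton has diameter at most $2\eps$.

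\emph{Step 3.} Consider a piece of $\gamma^\delta$ of diameter at least $\eps$. It runs along one side of a path in $\LC^\delta\cup\alpha^\delta$ of diameter at least $\eps/3$, and around everything attached to that side. This path consists of at most two pieces of branches and a piece of $\alpha^\delta$. By Theorem~\ref{thm:input}(c) and Step~2, with probability at least $1-\eps$ it contains a subpath of diameter at least $c(\eps)$ of $\alpha^\delta$, or of the branch of one of finitely many fixed points of $\LQ$.

By Step~1, there is a finite $A\subset\LQ$ such that, with probability at least $1-2\eps$, every such piece of $\gamma^\delta$ passes a point of $A$. Let $\delta\to0$ and then $\eps\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:curve}}\label{sub:proofcurve}

\begin{lemma}\label{lem:law}
Every subsequential limit $\gamma$ satisfies \eqref{eq:law}.
\end{lemma}
\begin{proof}
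Let $S^\delta$ be the union of the branches from $z_1^\delta,\dots,z_k^\delta$. It determines the order in which the contour visits these points. In this proof, $G^\mu_\delta$ is the Green function of $\Omega^\delta$ and $G^\mu_{\delta,S}$ is that of $\Omega^\delta\setminus S^\delta$. Let $s$ be a possible value of $S^\delta$ that is attached to $\partial$. The matrix-tree theorem gives
\[
\frac{\PP[S^\delta=s\text{ in }\LF^\delta]}{\PP[S^\delta=s\text{ in }\LT^\delta]}
=\frac{\det(1+m^2\delta^2G_{\delta,s})}{\det(1+m^2\delta^2G_\delta)}=e^{-\Lambda_\delta(s)},
\]
where
\[
\Lambda_\delta(s)=\int_0^m2\mu\int h^\mu_\delta(x)\,\ud x\,\ud\mu,\qquad h^\mu_\delta(x)=(G^\mu_\delta-G^\mu_{\delta,s})(x,x).
\]
By Lemma~\ref{lem:visit} and Theorem~\ref{thm:input}, it suffices to show that $\Lambda_\delta(S^\delta)\to\Lambda(S)$ in probability under the UST law. We have $0\le h^\mu_\delta\le h^0_\delta$, because $h_\delta^\mu(x)$ sums the weights of the loops at $x$ that meet $S^\delta$.

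We first bound the mean of $h^0_\delta$. Apply the determinant identity with a single extra edge, of conductance $\theta$, at $x$. Wilson's algorithm gives
\[
\E\left[\frac{1+\theta G_{\delta,S}(x,x)}{1+\theta G_\delta(x,x)}\right]\ge1-\theta\sum_iG_\delta(z_i,x).
\]
Differentiating at $\theta=0$, we get $\E h^0_\delta(x)\le\sum_iG_\delta(z_i,x)$. By \eqref{eq:logbound}, small neighbourhoods of $\partial\Omega$ and of the points $z_i$ contribute little to $\E\Lambda_\delta$.

Now let $x$ be at distance at least $d$ from $\partial\Omega$ and from the $z_i$. We claim that
\begin{equation}\label{eq:onearm}
\PP[\dist(x,S^\delta)\le r]\le C(d)\,r^{1/2}\qquad\text{for }r\ge\delta .
\end{equation}
Follow the walk from $z_i^\delta$, and consider its successive entrances into $B(x,r)$ from outside $B(x,2r)$. Their expected number is bounded, by \eqref{eq:logbound}. Suppose the final loop erasure meets $B(x,r)$. Then, at one of these entrance times, the current loop erasure stopped on reaching $B(x,2r)$ is never hit again. At each entrance time this has conditional probability $O(r^{1/2})$, by the Beurling estimate. This proves \eqref{eq:onearm}.

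The strong Markov property and \eqref{eq:logbound} give $h^0_\delta(x)\le C+C\log_+(1/(\dist(x,S^\delta)\vee\delta))$. So \eqref{eq:onearm} bounds $h^0_\delta(x)$ in $L^2$, and also shows that $S$ has zero area. Lemma~\ref{lem:green}(a) and (c) then show that $h^\mu_\delta(x)\to(G^\mu_\Omega-G^\mu_{\Omega\setminus S})(x,x)$ for $x\notin S$. Uniform integrability completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
Enumerate $\LQ$. Join $a$, those of the first $k$ points of $\LQ$ that $\gamma$ visits, and $b$ by segments, in the order of the visits. By Lemma~\ref{lem:dense}, these polygonal curves converge to $\gamma$ as $k\to\infty$. Their laws are determined by \eqref{eq:law} and inclusion--exclusion. Hence all subsequential limits have the same law.

The formula for $\PP[z\in\gamma]$ follows from \eqref{eq:root} and Lemmas~\ref{lem:green}(c) and~\ref{lem:visit}. It is the probability that the killed diffusion is absorbed before it is killed, so it is positive.

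Let $U\subset\Omega$ be a disc. Let $S_k$ be the union of the curves $S_z$ over the first $k$ points $z$ of $\LQ\cap U$. For $x\in U$, we have $\dist(x,S_k)\to0$, and $S_k$ is connected to $\partial\Omega$. So the diffusion from $x$ hits $S_k$ in a vanishing time and at a vanishing distance from $x$. Hence $(G^\mu_\Omega-G^\mu_{\Omega\setminus S_k})(x,x)\to\infty$ and $\Lambda(S_k)\to\infty$. By \eqref{eq:law},
\[\PP[\LQ\cap U\subset\gamma]=\lim_{k\to\infty}\E e^{-\Lambda(S_k)}=0 .\]
The range of $\gamma$ is closed and contains no rational disc, so it is nowhere dense.
\end{proof}

\section{Massive Peano curve: the Loewner chain}\label{sec:chain}

We keep the coupling of Section~\ref{sub:compare}. It remains to find the driving function of the limit.

\begin{proposition}\label{prop:chain}
The curve $\gamma$ satisfies Theorem~\ref{thm:main}\,\ref{it:2}.
\end{proposition}

Section~\ref{sub:prelim} shows that the discrete Loewner chains converge. Section~\ref{sub:obs} gives two observables. The first determines the quadratic variation, in Section~\ref{sub:qv}. The second determines the drift, in Section~\ref{sub:drift}.

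\subsection{Preliminaries}\label{sub:prelim}

Choose conformal maps $\varphi_\delta:(\Omega^\delta;a^\delta,b^\delta)\to(\HH;0,\infty)$ converging to $\varphi$. By Rad\'o's theorem their inverses converge uniformly. Let $W^\delta$ be the driving function of the simple curve $\varphi_\delta(\gamma^\delta)$.

\begin{lemma}\label{lem:loewner}
The curve $\varphi(\gamma)$ can be parametrized by half-plane capacity on $[0,\infty)$, and generates a Loewner chain with a continuous driving function $W$. In this parametrization $\gamma^\delta\to\gamma$ and $W^\delta\to W$ locally uniformly, almost surely.
\end{lemma}
\begin{proof}
Suppose that $\gamma$ is not constant on $[u,u']$. By Lemmas~\ref{lem:dense} and~\ref{lem:visit}, it visits some $z\in\LQ$ at the time $\tau_z\in(u,u')$. Then $z$ lies outside the hull of $\eta[0,u]$. That hull contains the hull of $\gamma[0,u]$, so the capacity of $\varphi(\gamma)$ increases strictly on $[u,u']$. The capacity is finite for $u<1$, since $b\notin\eta[0,u]$.

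Put $z_k=\varphi^{-1}(ik)$. By \eqref{eq:G} and Koebe's distortion theorem, $(G_\Omega1)(z_k)\to0$. Hence $\PP[z_k\in\gamma]\to1$, and the total capacity is infinite.

Capacity is continuous under uniform convergence of curves. So the convergence $\gamma^\delta\to\gamma$ also holds in the capacity parametrization. On bounded time intervals, the Beurling estimate gives
\[|W^\delta_t-W^\delta_s|\le C\big(\diam\varphi_\delta(\gamma^\delta[s,t])\big)^{1/2}.\]
Thus the $W^\delta$ are equicontinuous. By the Carath\'eodory kernel theorem, any limit of them drives the chain of hulls of $\varphi(\gamma)$, and so the limit is unique.
\end{proof}

From now on time is capacity, and the filtration is the usual augmentation of that of $\gamma$. If $t_\delta\to t$, then $\Omega^\delta\setminus\gamma^\delta[0,t_\delta]\to H_t$ in the sense of Section~\ref{sub:green}. Let $T_z$ be the time at which $z$ is swallowed. Put
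\[\sigma_z=\sigma_z^\eps=\inf\{t:\Im Z_t(z)\le\eps\text{ or }|W_t|\ge1/\eps\}\wedge(1/\eps).\]
Then $\sigma_z^\eps\uparrow T_z$ as $\eps\to0$. We use only values of $\eps$ for which the discrete versions of $\sigma_z$ converge almost surely, which excludes countably many values. Up to time $\sigma_z$, the bound \eqref{eq:logbound} holds with a deterministic constant, in the discrete and in the continuum. Moreover $P_t(z)$ is bounded below.

\subsection{Observables}\label{sub:obs}

\begin{lemma}\label{lem:obs}
Let $z\in\Omega$.
\begin{enumerate}[label=(\alph*)]
\item For every $w\ne z$, the process $G_t(z,w)$ stopped at $\sigma_z\wedge\sigma_w$ is a submartingale.
\item For almost every $w$, the process $G^m_t(z,w)$ stopped at $\sigma_z$ has a version which is a c\`adl\`ag martingale.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $\gamma^\delta[0,n]$, the forest is a massive spanning tree of the graph in which the revealed edges have been contracted or deleted. Write $G$ and $G^m$ for the Green functions of this graph. The next step either reveals nothing, or reveals an edge $e$ from $\partial$ to a vertex $x$. Put $p=G(x,x)$ and $p_m=G^m(x,x)\le p$. By Kirchhoff's formula, $e$ is present with probability $p_m$. Contracting or deleting $e$ changes $G(z,w)$ by
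\[
-\frac{G(z,x)G(x,w)}{p}\qquad\text{or}\qquad\frac{G(z,x)G(x,w)}{1-p},
\]
respectively. The same formulas hold for $G^m$, with $p_m$ in place of $p$. So $G^m(z,w)$ is a martingale, while the mean increment of $G(z,w)$ is
\[
G(z,x)G(x,w)\left(\frac{1-p_m}{1-p}-\frac{p_m}{p}\right)\ge0 .
\]
If $p=1$, then $e$ is the only edge from the component of $x$ to $\partial$. Before $\sigma_z$, this component is not that of $z$, and $G(z,\cdot)$ does not change. Part (a) now follows from Lemma~\ref{lem:green}(a) and bounded convergence.

For (b), write $t$ for a fixed time stopped at $\sigma_z$. We show that the discrete function $G^m(z,\cdot)$ converges in $L^2(\C)$ to $G_t^m(z,\cdot)$, in probability. By Lemma~\ref{lem:green}(c), it suffices to show that its integral over $\C\setminus H_t$ tends to zero.

The set $\Omega\setminus(H_t\cup\gamma[0,t])$ is open, and its contribution vanishes by Lemma~\ref{lem:green}(b) and \eqref{eq:logbound}. Next fix $x\in\Omega$ and consider the event $x\in\gamma[0,t]\setminus\{\gamma(t)\}$. By Lemma~\ref{lem:visit}, up to a vanishing probability, $x^\delta$ belongs to $\LC^\delta$ and has been visited by time $t$. Then $G^m(z,x^\delta)=0$. Fubini's theorem and \eqref{eq:logbound} show that $\gamma[0,t]$ contributes nothing either.

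Hence $G^m_{t\wedge\sigma_z}(z,\cdot)$ is a bounded martingale with values in $L^2(\C)$. This gives (b), with versions that are jointly measurable in $w$.
\end{proof}

By \eqref{eq:root}, the martingale in (b) is $m^{-2}$ times the conditional density of the root of $z$.

\subsection{The quadratic variation}\label{sub:qv}

\begin{lemma}\label{lem:qv}
We have $W=\sqrt8B+A$, where $B$ is a standard Brownian motion and $A$ is continuous and nonincreasing. For distinct $z,w$ and $t<T_z\wedge T_w$,
\begin{equation}\label{eq:dG}
\ud G_t(z,w)=-\frac1\pi P_t(z)P_t(w)\,\ud W_t .
\end{equation}
\end{lemma}
\begin{proof}
Regard \eqref{eq:G} as a function of $W$, $g_t(\varphi(z))$ and $g_t(\varphi(w))$. Let $\partial_t$ be the derivative along the Loewner flow at fixed $W$. Then $\partial_W\zeta=-1/(2\zeta)$ and $\partial_t\zeta=\zeta^{-3}$. For $F=\log\frac{\zeta+\omega}{\zeta-\omega}$ we find
\[
\partial_WF=-\frac1{\zeta\omega},\qquad\partial_W^2F=-\frac{\zeta^2+\omega^2}{2(\zeta\omega)^3},\qquad\partial_tF=\frac{2(\zeta^2+\omega^2)}{(\zeta\omega)^3}.
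\]
The same formulas hold with $\bar\omega$ in place of $\omega$. Hence $(\partial_t+4\partial_W^2)G=0$, and
\[
\partial_WG=-\frac1\pi P(z)P(w),\qquad\partial^2_WG=-\frac1{2\pi}P(z)P(w)\big(q(z)+q(w)\big),
\]
where
\[q=\frac{\Re\zeta^{-3}}{\Re\zeta^{-1}}=\frac{2\cos(\arg Z)-1}{|Z|}.\]

Since $\partial_WG<0$, the implicit function theorem expresses $W_t$ as a smooth function of $G_t(z,w)$ and of two processes of finite variation. By Lemma~\ref{lem:obs}(a), $W$ is a continuous semimartingale. Let $A$ be its finite variation part, and put $\nu_t=\langle W\rangle_t-8t$. By It\^o's formula and the submartingale property,
\[
\ud A_t+\tfrac14\big(q_t(z)+q_t(w)\big)\,\ud\nu_t\le0\qquad\text{on }[0,T_z\wedge T_w).
\]
This holds simultaneously for all distinct $z,w\in\LQ$.

Take densities with respect to $|\ud A|+|\ud\nu|$. At any time $t$, the function $q_t$ takes arbitrarily large values of both signs on $\LQ\cap H_t$, near the tip. So the density of $\nu$ vanishes almost everywhere, and that of $A$ is nonpositive. L\'evy's characterization and It\^o's formula give the lemma.
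\end{proof}

\subsection{Proof of Proposition~\ref{prop:chain}}\label{sub:drift}

The next lemma will exclude a singular part in $A$. It is deterministic and holds at every time, including the times when the curve swallows a hole.

\begin{lemma}\label{lem:pos}
For every $t$, there is $z\in\LQ\cap H_t$ with $m^2(G_tP_t)(z)<P_t(z)$.
\end{lemma}
\begin{proof}
Let $\zeta=\sqrt{Z_t(z)}$ tend to $0$ with $\arg\zeta\in[\pi/8,3\pi/8]$. From \eqref{eq:G},
\[
\frac{G_t(z,w)P_t(w)}{P_t(z)}\le C\min\Big(1,\frac{|\zeta|^2}{|\omega|^2}\Big)+C\log_+\frac{|\zeta|}{10|\zeta-\omega|}.
\]
The integral of the first term over $w\in H_t$ tends to zero by dominated convergence. By Koebe's distortion theorem, the integral of the second is at most a constant times the area of $\{w:|\omega-\zeta|\le|\zeta|/10\}$. This area tends to zero because $H_t$ has finite area.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
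Fix $z\in\LQ$, and let $M^w$ be the martingale version of $G^m_t(z,w)$ from Lemma~\ref{lem:obs}(b). Write $\ud\langle M^w,B\rangle_t=k_t(w)\,\ud t$. By \eqref{eq:logbound},
\[\E\int\!\!\int_0^{\sigma_z}k_t(w)^2\,\ud t\,\ud w<\infty .\]
So $k_t\in L^2$ for almost every $t<T_z$. Since $M^w\le G_t(z,w)$, the martingale $M^w$ vanishes after $T_w$, and $k_t$ is supported in $H_t$.

Fix another point $y$, outside the null set of Lemma~\ref{lem:obs}(b), and stop all processes at $\sigma_z\wedge\sigma_y$. Put $N^w_t=G_t(w,y)$. It tends to $0$ as $t\uparrow T_w$, because $Z_t(w)\to0$. So it is continuous at all times. By Lemma~\ref{lem:qv}, it is a bounded submartingale satisfying \eqref{eq:dG}, with the convention $P_t(w)=0$ for $t\ge T_w$.

The martingale part and the increasing part of $N^w$ therefore have $L^2$ norms at most $C+C\log_+(1/|w-y|)$. In particular $\E\int\!\int P_t(w)^2\,\ud t\,\ud w<\infty$ up to the stopping time. The operator $m^2G^m_t$ is symmetric and sub-Markovian, hence a contraction of $L^2$. So $\lambda$ is well defined and locally integrable.

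The resolvent identity \eqref{eq:res} reads
\begin{equation}\label{eq:key}
M^y_t=G_t(z,y)-m^2\int M^w_tN^w_t\,\ud w .
\end{equation}
Apply the product rule to $M^wN^w$ for each $w$. The norm bounds above are integrable in $w$, so Fubini's theorem allows us to integrate the finite variation parts and the brackets with $B$. Put
\[\hat P_t=P_t(z)-m^2\int M^w_{t-}P_t(w)\,\ud w .\]
Then $\hat P_t=P^m_t(z)$ for almost every $t$. Also $\hat P_t\ge P_t(z)-m^2(G_tP_t)(z)$ for every $t$.

Taking the bracket of \eqref{eq:key} with $B$ gives
\[
k_t(y)+m^2(G_tk_t)(y)=-\frac{\sqrt8}\pi P^m_t(z)P_t(y).
\]
Letting $\eps\to0$, we see that this holds for almost every $t<T_z$ and almost every $y\in H_t$. By Lemma~\ref{lem:res},
\begin{equation}\label{eq:k}
k_t=-\frac{\sqrt8}\pi P^m_t(z)\,P^m_t .
\end{equation}

The left side of \eqref{eq:key} is a martingale, so the finite variation part of the right side vanishes:
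\[
-\frac1\pi\hat P_t\,P_t(y)\,\ud A_t+\frac{\sqrt8\,m^2}\pi P_t(y)\Big(\int k_t(w)P_t(w)\,\ud w\Big)\ud t=0 .
\]
Divide by $P_t(y)$, substitute \eqref{eq:k}, and let $y$ run through a countable dense set. We obtain
\[\hat P_t\,(\ud A_t+\lambda_t\,\ud t)=0\qquad\text{on }[0,T_z).\]
By Lemma~\ref{lem:pos}, each time $t$ satisfies $t<T_z$ and $\hat P_t>0$ for some $z\in\LQ$. Hence $\ud A_t=-\lambda_t\,\ud t$. Finally $\lambda\ge0$ almost everywhere, because $A$ is nonincreasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:curve} and~\ref{prop:chain} give everything except the last sentence of \ref{it:3}. The set $\eta[0,t]$ has interior points, while $\gamma[0,t]$ has none. So the two laws are singular.

Suppose that $\int_0^t\lambda_s^2\,\ud s<N$ with positive probability, for some $N$. Stop when this integral reaches $N$ and apply Girsanov's theorem. On the event in question, the law of $W|_{[0,t]}$ is then absolutely continuous with respect to that of $\sqrt8B$. This contradicts singularity.
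\end{proof}

We finish with a comment on the relation between \eqref{eq:sde} and $\SLE_8$. Formally $-\lambda_t=8\,\partial_W\log\det(1+m^2G_t)$, so $\gamma$ should be $\SLE_8$ weighted by a ratio of determinants. Formula \eqref{eq:law} makes this exact for finitely many branches. However, the weight $e^{-\Lambda(S)}$ tends to zero as the branches become dense, and no density exists for the whole curve. For the same reason Girsanov's theorem does not give uniqueness for \eqref{eq:sde}. We do not claim that this equation alone determines the law of $\gamma$; the law is determined by \eqref{eq:law}.

\end{document}
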